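# Random flips of triangulations and a Markov process on the continuum random tree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Markov chain on triangulations of a convex $n$-gon, or on plane binary trees, which flips a uniformly chosen diagonal at each step. We prove that its relaxation time is of order exactly $n^2$; Aldous had conjectured $n^{3/2}$. We then show that on this time scale the stationary chain converges, along subsequences, to a reversible Markov process on the Brownian triangulation, and hence on the Brownian continuum random tree (CRT). Every limit is continuous in probability and has a spectral gap. The proofs use the conformal embedding of the CRT in the plane. A sum rule for the critical values of polynomials shows that the increments of this embedding satisfy the same fourth moment bound as those of Brownian motion. This estimate provides both the slowly varying functions and the flows which determine the time scale.

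## 1. Introduction

A triangulation of a convex $n$-gon is a maximal family of noncrossing diagonals. Its dual is a plane binary tree with $n$ leaves. A flip erases one diagonal and draws the other diagonal of the resulting quadrilateral. Aldous [6, 7] proved that a uniform triangulation converges, as $n\to\infty$, to a random triangulation $\Lambda$ of the disc, the Brownian triangulation. The dual tree, divided by $\sqrt n$, converges to the Brownian continuum random tree (CRT) [5].

Several Markov processes with values in continuum trees have been constructed. Abraham and Delmas [1] obtain one by pruning a Lévy tree. It is the continuous counterpart of the chains of Aldous and Pitman [10]. The passage from the discrete process to the continuous one, left open in [1], was carried out by He and Winkel [17]. Stationary processes arise by moving sub-trees [14] or single leaves [16, 21] to uniformly chosen places. In these examples the time scale can be read from the evolution of the sub-tree spanned by a few points.

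For flips, which are local moves, even the time scale has been an open problem. Aldous [8] conjectured that the relaxation time of the flip walk is of order $n^{3/2}$. Molloy, Reed and Steiger [23] proved a lower bound of this order on the mixing time. Upper bounds of order $n^5$, $n^3$ and $n^2$, up to logarithmic factors, were given in [22], in [13], and recently by Alev, Frishberg, Sarantis and Tetali [11]. We do not use these bounds.

We prove (Theorem 7.4) that the relaxation time of the flip walk satisfies
$$c\,n^2\le t_{\rm rel}\le C\,n^2 .$$
We then let the stationary walk make $n^2$ steps per unit of time. Theorem 8.1 states that every subsequence has a further subsequence which converges, in the sense of finite-dimensional distributions, to a process $(\Lambda_s,s\ge0)$ such that:

- each $\Lambda_s$ is a Brownian triangulation, and the rescaled dual trees converge jointly to the CRTs coded by the $\Lambda_s$;
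- the process is Markov, stationary and reversible;
- it is continuous in probability and its correlations decay exponentially.

We do not prove that the limit is independent of the subsequence, nor that it has continuous paths.

The main tool is the conformal map $\varphi$ of the exterior of the disc which glues the two ends of every chord of $\Lambda$. The existence and Hölder continuity of this map are due to Lin and Rohde; see [20]. We construct it in another way, which yields the estimate (Theorem 4.4)
$$\mathbb E\big[|\varphi(x+\lambda)-\varphi(x)|^4\big]\le C\lambda^2 .$$
A flip changes the Laurent coefficients of $\varphi$ by roughly the squared diameter of the modified part of the tree. The estimate therefore says that these coefficients move slowly. For the upper bound on $t_{\rm rel}$, we observe that a leaf which travels around the tree rotates the polygon by one step. We subtract from this flow the cycles of five flips inside pentagons, and what remains has small energy for the same reason. From the pruning process we use the law of the tagged fragment ([9]; see also [1], Corollary 9.2).

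Section 2 collects the facts we need about triangulations. Section 3 treats the welding of finitely many chords and the sum rule. We construct and estimate $\varphi$ in Section 4, and we study in Section 5 how it reacts when a piece of the tree is removed. Section 6 builds the test functions and the flows. Section 7 gives the relaxation time and Section 8 the limiting process.

We write $a\lesssim b$ for $a\le Cb$. The constant never depends on $n$ or on the scales involved. It may depend on which Laurent coefficients are considered.

## 2. Triangulations and the Brownian tree

### 2.1. The flip chain

We identify the unit circle with $\mathbb T=\mathbb R/\mathbb Z$ and place the vertices of the $n$-gon at the points $j/n$. The sides, labelled counterclockwise by $\mathbb Z/n\mathbb Z$, are the leaves of the dual tree. A *cherry* is a pair of consecutive sides in the same triangle.

Let $T_n$ be a uniform triangulation, and let $T^e$ be $T$ with the diagonal $e$ flipped. We set
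$$D(f)=\tfrac12\,\mathbb E\Big[\sum_e|f(T_n^e)-f(T_n)|^2\Big],\qquad \tau_n=\sup_f\frac{\operatorname{Var}f}{D(f)},\qquad \bar\tau(k)=\max_{j\le k}\tau_j ,$$
with $\tau_j=0$ for $j\le3$. Thus $t_{\rm rel}=(n-3)\tau_n$.

Let $\mathcal D$ be a random set of triangles of $T_n$ such that, given $\mathcal D$, $T_n$ is uniform among the triangulations containing $\mathcal D$. If the remaining polygons have at most $k$ sides, tensorization of the variance gives
$$\mathbb E[\operatorname{Var}(f\mid\mathcal D)]\le\bar\tau(k)D(f).\tag{2.1}$$

Suppose that $K\ge3$ sides are marked. A *branch triangle* has a mark beyond each of its three sides. The $K-2$ branch triangles form a tree, which we colour properly with two colours. For $K\ge4$, each polygon left by one colour class sees at most three marks or triangles, so its triangulation is unconstrained. Hence (2.1) applies to each colour class, with $k=3g+6$, where $g$ is the largest gap between marks.

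### 2.2. The Brownian triangulation

The following facts come from [5, 6, 7]. Let $X$ be a Brownian bridge indexed by $\mathbb T$. Write $x\sim y$ if $X_x=X_y$ is the minimum of $X$ on one of the two arcs joining $x$ to $y$. The quotient $\mathbb T/\!\sim$ is the CRT, and $\Lambda$ is the union of the chords between equivalent points. Its law is invariant under rotations. Each of its chords is a limit of sides of its triangles.

Let $S\subset\mathbb T$ be a finite set of at least three marks, independent of $X$, and let $\mathcal D_S$ be the set of branch triangles of $\Lambda$. The components of the disc minus these triangles are the *faces*. The arcs bounding a face $B$ have total length $|B|$. Put end to end, they form a circle, and the chords inside $B$ form a lamination of this circle, called the *filling* of $B$. Given $\mathcal D_S$, the fillings are independent Brownian triangulations.

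We realize all the $T_n$ on one space. Take $0$ and the first $n-1$ terms of an independent uniform sequence, and order them as $x_0=0<x_1<\dots<x_{n-1}$. Their branch triangles form a uniform plane binary tree, which we take as $T_n$. Then $T_n\to\Lambda$ a.s. for the Hausdorff distance.

Each of the $2n-3$ edges of the tree corresponds to a face. This face, with its length, its filling and its two ends, is the *decoration* of the edge. The decorations are independent of $T_n$. Their lengths are Dirichlet$(1/2,\dots,1/2)$, and after rescaling they are independent Brownian triangulations with two uniform points. So each of the following operations produces a marked Brownian triangulation conditioned on its tree:

- permuting the decorations;
- gluing them along another tree;
- discarding two of them, gluing the others along a tree with $n-1$ leaves, and rescaling.

### 2.3. Resampling an interval

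Fix $x\in\mathbb T$. For $\lambda\le1/4$, let $I(\lambda)=[x-\lambda,x+\lambda]$. Let $\mathcal G(\lambda)$ be generated by $X$ outside the interior of $I(\lambda)$ and by $\min_{I(\lambda)}X$, with $X$ taken up to an additive constant. These $\sigma$-fields decrease as $\lambda$ increases. We set
$$Y(\lambda)=(2\lambda)^{-1/2}\Big(X_{x-\lambda}+X_{x+\lambda}-2\min_{I(\lambda)}X\Big).$$

Cut the path on $I(\lambda)$ at its minimum, reverse the second part in time, and put it after the first. Given $\mathcal G(\lambda)$, the result is a first passage bridge. After scaling, it is a three-dimensional Bessel bridge from $Y(\lambda)$ to $0$, which we denote by $Z$.

**Lemma 2.1.** (i) *For $R\ge1$, we have $\mathbb E[Y(\lambda)^6\mid\mathcal G(R\lambda)]\le C_R+CR^{-3}Y(R\lambda)^6$. For all $\ell\le\lambda$, we have $\mathbb E[Y(\ell)^6\mid\mathcal G(\lambda)]\lesssim1+Y(\lambda)^6$.*

(ii) *Consider the points of $I(\lambda)$ which are joined by a chord to the outside of $I(\lambda)$. Given $\mathcal G(\lambda)$, the expected proportion of $I(\lambda)$ within distance $\rho$ of these points is at most $C(1+Y(\lambda))\sqrt{\rho/\lambda}$.*

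*Proof.* The process $Z$ is the norm of a linear function plus a three-dimensional Brownian bridge. The interval $I(\lambda)$ corresponds to at most two time intervals of the bridge built on $I(R\lambda)$, of total length $1/R$. This gives the first bound. The second follows by iterating it with a fixed large $R$.

The points in (ii) are times at which $Z$ reaches a new minimum. Let $\sigma$ be the length of the excursion of $Z$ above its running minimum which contains a uniform time. This is the tagged fragment of [9]: it is distributed as $\mathcal N^2/(\mathcal N^2+Y(\lambda)^2)$, with $\mathcal N$ standard normal. The expected proportion is at most $\mathbb E[1\wedge\rho/(\lambda\sigma)\mid\mathcal G(\lambda)]$, which gives (ii). ∎

## 3. Conformal welding of finite laminations

### 3.1. Filling a face

We parametrize the exterior of the disc by $W=e^{2\pi w}$, where $w=t+\mathrm ix$, $t>0$ and $x\in\mathbb T$. Derivatives and areas refer to $w$. Let $\Sigma$ be the compact set of univalent maps
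$$\varphi=W+\sum_{k\ge1}b_kW^{-k}.$$
We set $\kappa(x,t)=t|\varphi'(t+\mathrm ix)|$. The quantities $|b_k|$ and $\int_{t<1}|\varphi'|^2$ are bounded on $\Sigma$, and so is $\kappa(x,t)$ for $t\le1$. Koebe's theorem [24] gives, for $t,t'\le1$,
$$\kappa(x,t)\le CR^C\kappa(x',t')\quad\text{if }t/t',\ t'/t\text{ and }|x-x'|/t\text{ are at most }R.\tag{3.1}$$

A finite lamination $\mathcal C$ is a finite family of disjoint chords and triangles. For each face $B$, we glue a half-cylinder of circumference $|B|$ to $\{t\ge0\}$, isometrically along the arcs of $B$. Adding a point at each end gives a sphere. Its uniformization defines a map $\varphi_{\mathcal C}\in\Sigma$. This map is continuous up to $t=0$ and takes the same value at both ends of each chord.

The uniformization also gives, for each face, a conformal map $\zeta_B$ from the unit disc onto a Jordan domain $D_B$. Here the disc is the half-cylinder of $B$, with its end at $0$.

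We write $\mathcal C_n\to\mathcal C$ if the vertices of $\mathcal C_n$ accumulate only at vertices of $\mathcal C$, and if the arcs of each face of $\mathcal C$ are the limit in measure of those of a face of $\mathcal C_n$.

**Lemma 3.1.** (i) *If $\mathcal C_n\to\mathcal C$, then $\varphi_{\mathcal C_n}\to\varphi_{\mathcal C}$, and $|\zeta_B'(0)|$ converges for each face $B$ of $\mathcal C$.*

(ii) *Fill a face $B$ of $\mathcal C$ with a finite lamination $\mathcal C'$ rotated by $s$, where $|s|=1$. Then $\varphi_{\mathcal C}$ and the maps $\zeta$ of the other faces are composed with a map $\psi_s(\xi)=\xi+O(1/\xi)$ which is univalent outside $\overline{D_B}$. The family $(\psi_s)$ is the boundary value of a family holomorphic in $|s|<1$, and*
$$\psi_s(\xi)=\xi+s^2\,\frac{\zeta_B'(0)^2\,b_1(\mathcal C')}{\xi-\zeta_B(0)}+O(s^3).\tag{3.2}$$
*In particular, the mean of $\psi_s$ over $|s|=1$ is the identity.*

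*Proof.* (i) Outside small neighbourhoods of the vertices of $\mathcal C$, the surfaces are identified by maps whose dilatation tends to $1$. So any limit of the uniformizing maps is a conformal embedding of the surface of $\mathcal C$ minus finitely many points. These points are removable, and the normalization identifies the limit.

(ii) The surface is unchanged outside the disc of $B$, which gives $\psi_s$. For $0<|s|<1$, we keep the annulus $|s|\le|u|\le1$ of this disc and attach the faces of $\mathcal C'$, rotated by $\arg s$, to its inner circle. The modified disc embeds in the plane by a map which, on the annulus, equals
$$u+\sum_kb_k(\mathcal C')s^{k+1}u^{-k}.$$
The sphere is thus made of two planar domains, with a transition map which is holomorphic in $s$, including at $s=0$. Hence $\psi_s$ is holomorphic in $s$ [3], and (3.2) is Schiffer's variation formula [2]. The argument of (i) identifies the limit as $|s|\to1$. ∎

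### 3.2. A sum rule

Let $\Omega_N$ be the set of laminations with $N-1$ chords whose $N$ faces all have length $1/N$. The length of a chord is then a multiple of $1/N$, and its position is a real parameter. Let $\Lambda_N$ be distributed according to the normalized Lebesgue measure on $\Omega_N$. We set $\gamma_N=\mathbb E|b_1(\Lambda_N)|^2$.

We use the classical correspondence with polynomials [19]. The function $W^N$ extends to the sphere, where it is a polynomial $\xi^N-Nb_1\xi^{N-2}+\cdots$. Its critical values are the numbers $e^{2\pi\mathrm iNy_j}$, where $y_j$ is an endpoint of the $j$th chord. The coefficients are algebraic functions of the critical values.

Listing the chords by the arguments of their critical values gives a uniform minimal factorization of the $N$-cycle into transpositions. The chords of this factorization are within $1/N$ of those of $\Lambda_N$. By Féray and Kortchemski [15], they converge in distribution to $\Lambda$ for the Hausdorff distance, and therefore so does $\Lambda_N$.

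Let $S=\lambda\mathbb Z/\mathbb Z$, with $\lambda\le1/8$ dyadic. For $x\in S$, let $B_x$ be the region cut off by the outermost chord which separates $x$ from the other marks, if there is one. We denote by $\zeta_x$ the map $\zeta_{B_x}$ of the lamination in which the chords inside $B_x$, and only those, have been erased.

**Proposition 3.2.** *For the lamination $\Lambda_N$, we have*
$$\sum_{x\in S}\mathbb E\big[\gamma_{N|B_x|}\,|\zeta_x'(0)|^4\big]\le2\lambda .$$

*Proof.* Label the chords at random. Let $\partial_j$ be the derivative in the position of the $j$th chord, and set $a_j=(2\pi)^{-1}\operatorname{Im}(\bar b_1\partial_jb_1)$. These functions are integrable, because $b_1$ is algebraic and so has uniformly bounded variation when one chord moves. A rotation by $\theta$ multiplies $b_1$ by $e^{4\pi\mathrm i\theta}$. Hence
$$\sum_ja_j=2|b_1|^2\le2 .$$

Consider a face $B$ of a sub-lamination, and rotate its filling. This preserves $\Omega_N$ and its measure. By Lemma 3.1, along the orbit $b_1=\sum_{l\ge0}c_ls^l$. This function is bounded and algebraic, hence absolutely continuous on the circle. Parseval's formula shows that the mean of $\sum_{j\in B}a_j$ over the orbit is
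$$|B|^{-1}\sum_{l\ge 0} l\,|c_l|^2\ \ge\ 2|B|^{-1}\,|\zeta_B'(0)|^4\,|b_1(\text{filling})|^2.\tag{3.3}$$
Taking the single chord $j$ as the filling, we see that the mean $\bar a_j$ of $a_j$ over its own orbit is nonnegative.

Let $E_j$ be the event that chord $j$ lies strictly inside some $B_x$. It is a union of such single-chord orbits. Therefore
$$\mathbb E\sum_j\mathbf 1_{E_j}a_j=\mathbb E\sum_j\mathbf 1_{E_j}\bar a_j\le\mathbb E\sum_j\bar a_j\le2 .$$
Given $B_x$ and the chords outside it, its filling is distributed as $\Lambda_{N|B_x|}$. We apply (3.3) to each $B_x$ and use $|B_x|\le2\lambda$. ∎

## 4. Conformal welding of the Brownian triangulation

### 4.1. Construction

We say that $(x,\lambda)$ is *good* if:

- $x$ lies in an interval of length at least $\lambda/2$, contained in $(x-\lambda,x+\lambda)$, at both ends of which $X$ attains its minimum over that interval;
- $\min_{[x-\lambda,x+\lambda]}X\ge\max(X_{x-2\lambda},X_{x+2\lambda})+\sqrt\lambda$;
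- $|X_y-X_{y'}|\le L\lambda^{1/6}|y-y'|^{1/3}$ on $[x-2\lambda,x+2\lambda]$.

We fix $L$ large enough that this event has positive probability $p_0$ for Brownian motion. By scaling, $p_0$ does not depend on $\lambda$.

**Proposition 4.1.** *There is a random $\varphi\in\Sigma$, measurable with respect to $\Lambda$, such that $\mathbb E[\varphi\mid\mathcal D_S]=\varphi_{\mathcal D_S}$ for every $S$. Rotating $\Lambda$ by $\theta$ multiplies $b_k$ by $e^{2\pi\mathrm i(k+1)\theta}$ a.s. Moreover $\mathbb E|b_1|^2>0$, and for dyadic $\lambda\le1/8$,*
$$\mathbb E\big[\kappa(x,\lambda)^4;\ (x,\lambda)\text{ is good}\big]\lesssim\lambda^2 .\tag{4.1}$$

*Proof.* *First step: a martingale.* Group the chords of $\Lambda_N$ which separate $S$ according to the bipartition they induce. In each group, erase every chord lying between the first and the last one. If the group isolates a single mark, erase instead everything beyond its outermost chord. Call the result $\mathcal C_N(S)$.

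Given $\mathcal C_N(S)$, the erased fillings are independent and invariant under rotations. Lemma 3.1(ii) gives $\mathbb E[\varphi_{\Lambda_N}\mid\mathcal C_N(S)]=\varphi_{\mathcal C_N(S)}$. When $\Lambda_N\to\Lambda$, we have $\mathcal C_N(S)\to\mathcal D_S$. For $S\subset S'$, the tower property and Lemma 3.1(i) then give
$$\mathbb E[\varphi_{\mathcal D_{S'}}\mid\mathcal D_S]=\varphi_{\mathcal D_S}.$$
We define $\varphi$ as the limit of this martingale along an increasing sequence of sets with dense union. Two sequences give the same limit as their union, which proves the statement on rotations.

Jensen's inequality bounds both $\mathbb E|b_1|^2$ and $\liminf\gamma_N$ from below by $\mathbb E|b_1(\mathcal D_S)|^2$, with $|S|=3$. This is positive: the branch triangle is close to a diameter with positive probability, and $|b_1|=1/2$ for a diameter.

Now let $S=\lambda\mathbb Z/\mathbb Z$ and $S'\supset S$. By Lemma 3.1(ii), averaging $\zeta_x'(0)$ over the erased fillings gives its value for $\mathcal C_N(S')$. We deduce from Proposition 3.2, Jensen's inequality and Fatou's lemma that, for the lamination $\mathcal D_{S'}$,
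$$\sum_{x\in S}\mathbb E|\zeta_x'(0)|^4\lesssim\lambda .\tag{4.2}$$

*Second step: a distortion bound.* Let $x\in S$ be such that $(x,\lambda)$ is good. Let $\mathcal C$ be $\mathcal D_{S'}$ with $B=B_x$ emptied. Since $\lambda/2\le|B|\le2\lambda$, Koebe's theorem in the flat strip which crosses the arc of $B$ gives $\kappa_{\mathcal C}(x,\lambda)\lesssim|\zeta_x'(0)|$. We show that refilling $B$ changes the left side by a bounded factor.

Set $u=0$ outside $[x-2\lambda,x+2\lambda]$. Inside this interval, set
$$u(y)=1\wedge\lambda^{-1/2}\Big(\min_{[x,y]}X-\max(X_{x-2\lambda},X_{x+2\lambda})\Big)_+ ,$$
where $[x,y]$ is the interval between $x$ and $y$. This function is constant on equivalence classes and equals $1$ on $[x-\lambda,x+\lambda]$. It is monotone on each side of $x$. Its squared oscillations on consecutive intervals of length $t\le\lambda$ therefore sum to at most $C(t/\lambda)^{1/3}$.

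We extend $u$ harmonically to the disc of each face. We extend it to $\{t>0\}$ as $(1-t/\lambda)_+$ times its average on $[y-t,y+t]$. Summing over dyadic scales shows that this extension has bounded Dirichlet integral. It equals $1$ on $D_B$ and $0$ on $\varphi_{\mathcal C}(\{t\ge\lambda\})$.

These two sets are thus at extremal distance at least $c$. By Teichmüller's theorem [2], their Euclidean distance is at least $c'\operatorname{diam}D_B$. The map $\psi$ of Lemma 3.1 is univalent outside $\overline{D_B}$, so $|\psi'|\lesssim1$ on the second set.

Hence $\kappa_{\mathcal D_{S'}}(x,\lambda)\lesssim|\zeta_x'(0)|$ on the good event. We insert this in (4.2), let $S'$ become dense, and use rotation invariance. ∎

### 4.2. Regularity

Let $\operatorname{osc}(x,\lambda)$ be the oscillation of $\varphi$ on the box $\{|y-x|\le\lambda,\ 0<t\le\lambda\}$. Integrating along vertical lines and using (3.1), we get for dyadic $\lambda$
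$$\operatorname{osc}(x,\lambda)\lesssim\sum_{j\ge0}\max\big\{\kappa(y,2^{-j}\lambda):\ y\in2^{-j}\lambda\mathbb Z,\ |y-x|\le2\lambda\big\}.\tag{4.3}$$
In particular,
$$\|\operatorname{osc}(x,\lambda)\|_4\lesssim\sum_{j\ge0}2^{j/4}\,\|\kappa(x,2^{-j}\lambda)\|_4 .\tag{4.4}$$

For dyadic $R\ge2$, let $\mathcal B(\lambda,R)$ be the event that $(y,\lambda/R)$ is good for less than a proportion $p_0/2$ of the points $y\in I(\lambda)$. From (3.1), (4.1) and Fubini's theorem, we get
$$\mathbb E\,\kappa(x,\lambda)^4\le CR^C\lambda^2+\mathbb E\big[\kappa(x,\lambda)^4;\ \mathcal B(\lambda,R)\big].\tag{4.5}$$

We say that a function on $\mathbb T$ has *zero quadratic variation* if the sum of its squared oscillations on the dyadic intervals of length $\lambda$ tends to $0$ with $\lambda$.

**Proposition 4.2.** *Almost surely, $\varphi$ is Hölder continuous up to $t=0$, its boundary values have zero quadratic variation, and $\varphi(x)=\varphi(y)$ if and only if $x\sim y$. In particular, the polynomials in the $b_k$ and $\bar b_k$ are dense in $L^2(\Lambda)$.*

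*Proof.* On an interval of length $1/2$, the increments of $X$ have a bounded density with respect to those of Brownian motion. For the latter, the proportion of good points is an average of empirical means of order $R$ independent variables. So $\mathbb P(\mathcal B(\lambda,R))\lesssim e^{-cR}$.

Taking for $R$ a small power of $1/\lambda$ in (4.5) gives
$$\mathbb E\,\kappa(x,\lambda)^4\lesssim\lambda^{3/2}.\tag{4.6}$$
Hölder continuity follows from (4.4) and the Borel–Cantelli lemma.

Smith and Stegenga [25] proved that the quasi-hyperbolic distance of a Hölder domain is exponentially integrable. Here this gives $\int_{t<1}t^{-a}|\varphi'|^2<\infty$ for some $a>0$. Thus $\sum_{y\in\lambda\mathbb Z/\mathbb Z}\kappa(y,\lambda)^2=O(\lambda^a)$, and (4.3) gives zero quadratic variation.

If $x$ and $y$ are vertices of a triangle of $\mathcal D_S$, then $\mathbb E[\varphi(x)-\varphi(y)\mid\mathcal D_{S'}]=0$ for all $S'\supset S$. So $\varphi(x)=\varphi(y)$. By continuity, this holds whenever $x\sim y$.

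Conversely, assume that $\varphi(x)=\varphi(y)$ and $x\not\sim y$. The image of the hyperbolic geodesic from $x$ to $y$ is a Jordan curve. So $\varphi$ takes the value $\varphi(x)$ at the ends of every chord which separates $x$ from $y$. These ends cover a nontrivial path of the tree. Since $X$ is Hölder continuous, they form a set of positive dimension, hence of positive logarithmic capacity. By Beurling's theorem ([24], Chapter 9), a univalent map is not constant on such a set. ∎

We shall integrate by parts across the tree. A function on $\{t\ge0\}$ is *admissible* for a compact tree which is a quotient of $\mathbb T$ if:

- it is continuous, and locally Lipschitz on $\{t>0\}$;
- its Dirichlet integral on $\{t<1\}$ is finite;
- its boundary values factor through the tree and have zero quadratic variation.

**Lemma 4.3.** *If $U$ and $V$ are admissible for the same tree, then $\oint_{t=t_0}U\,dV=\int_{t<t_0}dU\wedge dV$. If $V$ is admissible, and is holomorphic and $O(1/W)$ near infinity, then $\|\partial V\|_2=\|\bar\partial V\|_2$.*

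*Proof.* We may assume that $U$ and $V$ are real. The loop $(U,V)$ at $t=0$ has an image of zero area. Since it factors through a tree, its winding number vanishes off this image. The degree formula then gives the first claim. We get the second by applying it to $(\bar V,V)$ and letting $t_0\to\infty$. ∎

For a set of diameter $\delta$ in the plane, a *collapsing map* $\pi$ is a Lipschitz map, with bounded constant, which is constant near this set and equal to the identity outside a disc of radius $C\delta$.

### 4.3. The fourth moment

Let $\mathcal A(x,\rho,\ell)$ be the event that a chord of $\Lambda$ whose ends are at distance at least $\ell$ has an end within distance $\rho$ of $x$.

**Theorem 4.4.** *For $\lambda\le1/4$, we have:*

(i) $\mathbb E[\operatorname{osc}(x,\lambda)^4]\lesssim\lambda^2$ *and* $\mathbb E[\kappa(x,\lambda)^4]\lesssim\lambda^2$;

(ii) $\mathbb E[\kappa(x,\lambda)^4;\ \mathcal A(x,\rho,\ell)]\lesssim\lambda^2\sqrt{\rho/\ell}$ *for* $\rho\le\ell\le\lambda$.

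*Proof.* Let $\Xi(\lambda)^2$ be the conditional essential supremum, given $\mathcal G(\lambda)$, of the integral of $|\varphi'|^2$ over the box $\{|y-x|\le\lambda,\ t\le\lambda\}$. It increases with $\lambda$. We claim that
$$\kappa(x,\lambda)\lesssim\Xi(\lambda)\lesssim\operatorname{osc}(x,\lambda).\tag{4.7}$$
The first inequality follows from (3.1).

For the second, let $\tilde X$ be a conditionally independent copy of $X$ given $\mathcal G(\lambda)$, with map $\tilde\varphi$. Let $\pi$ collapse the image of the box under $\varphi$. Outside $I(\lambda)$, the two paths induce the same relation. A point outside $I(\lambda)$ which is joined to $I(\lambda)$ for $\tilde X$ is also joined to it for $X$, since the minima agree. So $\pi\circ\varphi$ is admissible for the tree of $\tilde X$. Lemma 4.3 gives
$$\|\partial(\pi\circ\varphi-\tilde\varphi)\|_2=\|\bar\partial(\pi\circ\varphi)\|_2\lesssim\operatorname{osc}(x,\lambda).$$
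Since $\pi\circ\varphi$ is constant on the box, (4.7) follows.

Fix $\varepsilon>0$ and set $v(\lambda)=\lambda^2+\varepsilon\lambda^{3/2}$. By (4.6), the quantity $M=1+\sup_\lambda\mathbb E\,\kappa(x,\lambda)^4/v(\lambda)$ is finite. By (4.4) and (4.7), $\mathbb E\,\Xi(\lambda)^4\lesssim Mv(\lambda)$.

Let $N(\lambda)=\mathbb E[\Xi(\lambda)^4Y(\lambda)^6]$. Bounding $\Xi(\lambda)$ by $\Xi(R\lambda)$ and using Lemma 2.1(i), we get
$$N(\lambda)\le C_RMv(\lambda)+CR^{-3}N(R\lambda).$$
We have $v(R\lambda)\le R^2v(\lambda)$, so iteration with a fixed large $R$ gives $N(\lambda)\lesssim Mv(\lambda)$.

On $\{Y(\lambda)\le y\}$, the probability $\mathbb P(\mathcal B(\lambda,R)\mid\mathcal G(\lambda))$ tends to $0$ as $R\to\infty$, uniformly in $\lambda$. Indeed, goodness is invariant under time reversal, so it can be read on the bridge $Z$, except for a proportion $O(1/R)$ of the points. On $[\delta,1-\delta]$, the increments of $Z$ have a density bounded by $C(\delta,y)$ with respect to Brownian motion. The law of large numbers then applies.

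We choose first $y$ and then $R$ large. The last term of (4.5) is then at most
$$C\,\mathbb E\big[\Xi(\lambda)^4;\ \mathcal B(\lambda,R),\ Y(\lambda)\le y\big]+Cy^{-6}N(\lambda),$$
which is an arbitrarily small multiple of $Mv(\lambda)$. Hence $M\le C+M/2$, with $C$ independent of $\varepsilon$. Letting $\varepsilon\to0$ proves (i), and also
$$\mathbb E\big[\Xi(\lambda)^4(1+Y(\lambda)^6)\big]\lesssim\lambda^2.\tag{4.8}$$

For (ii), we may assume $\rho\le\ell/8$. By rotation invariance, we may replace $x$ by a uniform point $x'$ of $I(\ell/4)$. Then $\kappa(x',\lambda)\lesssim\Xi(\lambda)$, and the chord in $\mathcal A(x',\rho,\ell)$ leaves $I(\ell/2)$. We condition on $\mathcal G(\ell/2)$ and apply Lemma 2.1(ii). We then condition on $\mathcal G(\lambda)$ and apply Lemma 2.1(i) and (4.8). ∎

## 5. Removing a piece of the tree

In this section, $\Lambda$ and $\tilde\Lambda$ are fixed laminations whose maps have the properties of Proposition 4.2.

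A *piece* $J$ is a union of at most ten closed arcs with disjoint interiors, whose image in the tree is connected. Let $m=|J|$ and let $r$ be the diameter of $J$ in $\mathbb T$. We define $\Lambda/J$ by identifying all the points of $J$ and applying the map
$$p_J(x)=\frac{x-|J\cap[0,x]|}{1-m}.$$
Its quotient is again a tree. For an arc $A$ of $J$, let $x_A$ be its midpoint. We set
$$Q(\Lambda,J)=m+\sum_A\Big[\operatorname{osc}(x_A,21|A|)^2+\sum_{|A|\le\lambda\le1/4}\frac{|A|}\lambda\Big(1\wedge\frac r\lambda\Big)\kappa(x_A,\lambda)^2\Big].$$
Here and below, sums over $\lambda$ are dyadic. The factor $r/\lambda$ expresses a cancellation at large scales, without which we would lose a logarithm.

**Proposition 5.1.** *For each $k\ge1$ there are numbers $\beta_k(\Lambda,J)$ such that $|\beta_k(\Lambda,J)-b_k(\Lambda)|^2\lesssim1\wedge Q(\Lambda,J)$ and the following hold.*

(i) *If $\Lambda/J=\tilde\Lambda$, then $|\beta_k(\Lambda,J)-b_k(\tilde\Lambda)|\lesssim Q(\Lambda,J)$.*

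(ii) *Assume that $\Lambda/J=\tilde\Lambda/\tilde J$, $p_J(J)=p_{\tilde J}(\tilde J)$ and $|J|=|\tilde J|$. Let $J_1$ and $\tilde J_1$ be pieces of equal length, possibly empty, made of arcs of $J$ and of $\tilde J$ respectively. Then*
$$|\beta_k(\Lambda,J_1)-\beta_k(\tilde\Lambda,\tilde J_1)|\lesssim Q(\Lambda,J)+Q(\tilde\Lambda,\tilde J).$$

*Proof.* If $m>1/100$, we set $\beta_k=b_k$, and the bounds are trivial because $Q\ge m$. We assume from now on that $m\le1/100$.

*First step: an almost conformal map.* Let $\chi$ be a Lipschitz cutoff, equal to $1$ for $t\le1/4$ and to $0$ for $t\ge1/2$. Let $\eta(x,t)$ be $\chi(t)$ times the average of $y-p_J(y)$ over $[x-t,x+t]$. Set $\Phi(x,t)=(x-\eta(x,t),t)$. Then $|\eta|\lesssim m$ and
$$|\nabla\eta|\lesssim m+\sum_A\frac{|A|}t\,\mathbf 1_{\{\operatorname{dist}(x,A)\le t\}} .$$
Outside the boxes of size $21|A|$ around the points $x_A$, the set $J$ fills at most a quarter of $[x-t,x+t]$. So $\Phi$ is locally bi-Lipschitz there, with bounded constants.

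The images of these boxes under $\varphi$ have a connected union. Let $\pi$ collapse it, and set $U=\pi\circ\varphi\circ\Phi^{-1}$. This function is well defined, is admissible for $\Lambda/J$, and equals $\varphi$ for $t\ge C$. We have $\|\bar\partial U\|_2^2\lesssim q$, where
$$q=m+\sum_A\Big[\operatorname{osc}(x_A,21|A|)^2+\sum_{|A|\le\lambda\le1/4}\frac{|A|^2}{\lambda^2}\,\kappa(x_A,\lambda)^2\Big]\lesssim1\wedge Q(\Lambda,J).$$
Let $P_k$ be the Faber polynomial, defined by $P_k(\varphi)=W^k+O(1/W)$. Its coefficients are bounded on $\Sigma$. We set $U_k=P_k(U)$.

*Second step: a bilinear identity.* Assume that $\Lambda/J=\tilde\Lambda/\tilde J$, where $\tilde J$ may be empty. Define $\tilde U$, $\tilde U_k$ and $\tilde q$ in the same way. Lemma 4.3 gives
$$\|\partial(U_k-\tilde U_k)\|_2^2\lesssim q+\tilde q.\tag{5.1}$$
We also apply it to the pair $(U_k,\tilde U-U)$ and compute the residue at infinity. For a constant $c_k$ depending only on $k$, this gives
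$$b_k-\tilde b_k=c_k\int\big(\partial U_k\,\bar\partial\tilde U-\bar\partial U_k\,\partial\tilde U\big).$$
By (5.1) and the Cauchy–Schwarz inequality, we may replace $\partial U_k$ by $\partial\tilde U_k$ in the first term, and $\partial\tilde U$ by $\partial U$ in the second, with an error $O(q+\tilde q)$. Note that $\bar\partial U_k\,\partial U=\partial U_k\,\bar\partial U$. We therefore define
$$\beta_k(\Lambda,J)=b_k+c_k\int\partial U_k\,\bar\partial U .$$
Then $|\beta_k-b_k|\lesssim\sqrt q$, and
$$|\beta_k(\Lambda,J)-\beta_k(\tilde\Lambda,\tilde J)|\lesssim q+\tilde q.\tag{5.2}$$
Taking $\tilde J$ empty proves (i).

*Third step: large scales.* We assume the hypotheses of (ii). Fix $x_*\in J$. The diameters of $J$ and $\tilde J$ are comparable, and both sets lie within distance $10r$ of $x_*$.

Changing variables by $\Phi$ shows that $\beta_k-b_k$ is a constant multiple of $\int(P_k\circ\varphi)'\,\varphi'\,\bar\partial\eta$, taken outside the boxes, up to an error $O(q)$. The region $t\le100r$ contributes $O(Q)$.

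Let $\mathcal K=\{100r<t<1/4,\ |x-x_*|<t\}$ and $\omega=\bar\partial\big((x-x_*)/2t\big)$. For $t>100r$, the difference $\bar\partial\eta-m\omega\mathbf 1_{\mathcal K}$ is:

- $O(m/t)$ within distance $O(r)$ of the sides of $\mathcal K$;
- $O(m+mr/t^2)$ in the rest of $\mathcal K$;
- $O(m)$ elsewhere.

Its contribution is thus $O(Q)$ as well. The same computation applies to $J_1$. It gives, for a constant $c_k'$,
$$\beta_k(\Lambda,J_1)=b_k+|J_1|\,\mathcal L(\varphi)+O(Q(\Lambda,J)),\qquad\mathcal L(\varphi)=c_k'\int_{\mathcal K}(P_k\circ\varphi)'\,\varphi'\,\omega ,\tag{5.3}$$
and likewise for $\tilde\Lambda$.

On $\mathcal K$, the map $\Phi$ moves points by $O(m)$, and $|\varphi''|\lesssim|\varphi'|/t$. Hence $\int_{\mathcal K}|\partial U_k-(P_k\circ\varphi)'|^2\lesssim q$. Also $\int_{\mathcal K}m^2|\omega\varphi'|^2\lesssim q$. With (5.1) and the Cauchy–Schwarz inequality, we get
$$m\,|\mathcal L(\varphi)-\mathcal L(\tilde\varphi)|\lesssim q+\tilde q .$$
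Together with (5.2), and (5.3) for $J_1=J$, this bounds $|b_k-\tilde b_k|$ by $C(Q+\tilde Q)$. Another use of (5.3) gives (ii). ∎

## 6. Test functions and flows

We return to the coupling of Section 2.2. For a diagonal $e$ of $T_n$, let $J_e$ be the piece formed by the decorations of $e$ and of the four sides of its quadrilateral. Each decoration has two arcs, each contained in a gap between consecutive marks. We set $Q_e=Q(\Lambda,J_e)$.

**Lemma 6.1.** *We have $\mathbb E\sum_eQ_e^2\lesssim1/n$.*

*Proof.* Each arc $A$ belongs to at most five pieces. After a uniform rotation, the marks are independent uniform points, independent of $\Lambda$. Let $g(x)$ be the length of the gap which contains $x$. It has exponential tails on the scale $1/n$. The terms $m$ contribute at most $C\,\mathbb E\int g\lesssim1/n$.

An arc of length between $4\lambda$ and $8\lambda$ contains a dyadic interval of length $\lambda$ without marks. So by Theorem 4.4(i), the oscillation terms contribute at most $C\sum_\lambda\lambda e^{-n\lambda}\lesssim1/n$.

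By the Cauchy–Schwarz inequality and (3.1), the terms with $\lambda\le1/n$ contribute at most
$$C\sum_{\lambda\le1/n}\lambda^{-1}\int\mathbb E\,\kappa(x,\lambda)^4\,dx\lesssim1/n .$$

Let $r(x)$ be the largest diameter of a piece containing $x$. In the same way, the remaining terms contribute at most
$$C\sum_{\lambda>1/n}(n\lambda)^{1/100}\lambda^{-2}\int\mathbb E\Big[g(x)\,\kappa(x,\lambda)^4\Big(1\wedge\frac{r(x)}\lambda\Big)^2\Big]dx .$$
It is enough to bound the last expectation by $Cn^{-1}\lambda^2(n\lambda)^{-1/88}$. This is clear on the event $r(x)\le2\sqrt{\lambda/n}$.

Otherwise, set $\rho_j=n^{-1}(n\lambda)^{j/44}$ for $1\le j\le22$. Some piece containing $x$ reaches beyond distance $\rho_{22}$ from $x$. Its arcs have at most twenty endpoints, so for some $j\le21$ there is none at a distance between $\rho_j$ and $\rho_{j+1}$. The piece is connected in the tree, so this range of distances is crossed by an arc or by a chord.

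In the first case, one of two given intervals of length $\rho_{j+1}-\rho_j$ has no marks. This event is independent of $\Lambda$ and has probability at most $C\exp(-c(n\lambda)^{1/22})$. In the second case, for $n\lambda$ large, the event $\mathcal A(x,\rho_j,\rho_{j+1}/2)$ occurs, and Theorem 4.4(ii) applies. ∎

We write $f_n\to f$ when $f_n(T_n)\to f(\Lambda)$ in $L^2$. A monomial $F$ in the $b_k$ and $\bar b_k$ has a *frequency* $\nu\in\mathbb Z$: a rotation by $\theta$ multiplies it by $e^{2\pi\mathrm i\nu\theta}$.

**Theorem 6.2.** *Let $F$ be a monomial of frequency $\nu$.*

(i) *There are bounded functions $g_n\to F$ with $D(g_n)\lesssim1/n$.*

(ii) *If $\nu\ne0$, there are bounded functions $H_n\to F$ such that, for large $n$ and every $f$,*
$$|\mathbb E[fH_n]|^2\lesssim n\,D(f).$$

*Proof.* Write $F=\Psi(b)$, where $\Psi$ is a bounded Lipschitz function of finitely many coefficients. Let $\vartheta=n^{-1}\sum_j(x_j-j/n)$, and set
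$$g_n(T)=\mathbb E\big[e^{-2\pi\mathrm i\nu\vartheta}F(\Lambda)\mid T_n=T\big].$$
The integrand is unchanged when $\Lambda$ and the marks are rotated together. Relabelling each leaf $j+1$ as $j$ increases $\vartheta$ by $1/n$, so it multiplies $g_n$ by $e^{-2\pi\mathrm i\nu/n}$. Since $\vartheta\to0$ and $T_n\to\Lambda$, we have $g_n\to F$.

Set $\bar Q_e(T)=\mathbb E[Q_e\mid T_n=T]+1/n$. Lemma 6.1 gives $\mathbb E\sum_e\bar Q_e^2\lesssim1/n$.

Gluing the decorations of $T$ along $T^e$ couples the two conditional laws. It changes $\vartheta$ by $O(|J_e|)$, and it leaves $\Lambda/J_e$ unchanged. Proposition 5.1(ii) with $J_1$ empty gives
$$|g_n(T)-g_n(T^e)|\lesssim\bar Q_e(T)+\bar Q_e(T^e).$$
This proves (i).

For (ii), we build a flow. Let $a$ be a side of the quadrilateral of $e$, and let $J_{e,a}$ be the piece formed by the decorations of $e$ and $a$. We set
$$\Gamma(T;e,a)=\mathbb E\big[e^{-2\pi\mathrm i\nu\vartheta}\,\Psi(\beta(\Lambda,J_{e,a}))\mid T_n=T\big].$$
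We apply Proposition 5.1(ii) to the flip of $e$, and then to the exchange of the decorations of two sides $a$ and $a'$. This gives
$$\begin{aligned}|\Gamma(T;e,a)-\Gamma(T^e;e,a)|&\lesssim\bar Q_e(T)+\bar Q_e(T^e),\\ |\Gamma(T;e,a)-\Gamma(T;e,a')|&\lesssim\bar Q_e(T).\end{aligned}\tag{6.1}$$

We call $a$ *positive* for the flip $T\to T^e$ if the apex of the triangle on $a$, inside the quadrilateral, moves counterclockwise. Two sides are positive for this flip, and the other two for the reverse flip. We now attach a number $G(e,a)$ to each side, with the same value for $T$ and $T^e$.

*First case: $a$ is a diagonal.* Erasing $e$ and $a$ leaves a pentagon. Let $G(e,a)$ be the mean of the values of $\Gamma$ over its five triangulations. Each of these is a fan at a vertex $v$ of the pentagon. A flip for which the other diagonal is positive takes the fan at $v$ to the fan at $v+2$. These five flips form a directed cycle. So, summing over all flips and their positive sides of this kind,
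$$\sum G(e,a)\,\big(f(T^e)-f(T)\big)=0.\tag{6.2}$$

*Second case: $a$ is the leaf $j$.* Let $V_j$ be the tree $T$ without this leaf, with the leaves $j+1,j+2,\dots$ relabelled $0,1,\dots$. We set
$$G(e,a)=G_j(T)=e^{2\pi\mathrm i\nu j/n}\,g_{n-1}(V_j).$$
Given $T$, the lamination $\Lambda/J_{e,a}$ is a marked Brownian triangulation with tree $V_j$. Its angle is $\vartheta+j/n+O(|J_{e,a}|+1/n)$. Proposition 5.1(i) gives
$$|G_j(T)-\Gamma(T;e,a)|\lesssim\bar Q_e(T).\tag{6.3}$$

For fixed $j$ and $V_j$, the flips for which $j$ is positive form a directed path. It goes from the tree with the cherry $(j,j+1)$ to the tree with the cherry $(j-1,j)$. Summing over all flips and their positive leaves, we get
$$\sum G(e,a)\,\big(f(T^e)-f(T)\big)=\sum_Tf(T)\sum_{\text{cherries }(j-1,j)}\big(G_j(T)-G_{j-1}(T)\big).\tag{6.4}$$
At a cherry, $V_j$ and $V_{j-1}$ differ by one relabelling. Hence $G_{j-1}=e^{2\pi\mathrm i\nu/(n(n-1))}G_j$.

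We now define
$$H_n=\frac4n\sum_{\text{cherries }(j-1,j)}G_j .$$
We add (6.2) and (6.4) and pair each flip with its reverse. Let $a,c$ be the positive sides and $b,d$ the other two. We obtain
$$\frac n4\big(1-e^{2\pi\mathrm i\nu/(n(n-1))}\big)\,\mathbb E[fH_n]=\frac12\,\mathbb E\sum_e\theta_e\,\big(f(T_n^e)-f(T_n)\big),$$
where
$$\theta_e=G(e,a)-G(e,b)+G(e,c)-G(e,d).$$
By (6.1) and (6.3), $|\theta_e|$ is bounded by a constant times the sum of the $\bar Q$ over this flip and the flips of the pentagons containing it. Each flip lies in at most four pentagons, so $\mathbb E\sum_e|\theta_e|^2\lesssim1/n$. The factor on the left has modulus of order $1/n$. The Cauchy–Schwarz inequality gives the bound in (ii).

It remains to identify the limit of $H_n$. By (6.3) and the bound $|\beta-b|^2\lesssim Q$, we have $\mathbb E[n^{-1}\sum_j|G_j-g_n|]\to0$. The number of cherries divided by $n$ tends to $1/4$ in probability [4]. Hence $H_n\to F$. ∎

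## 7. The relaxation time

Theorem 6.2(ii) only controls functions of the macroscopic triangulation. We first show that slow functions are of this kind. We say that a sequence $(f_n)$, possibly defined along a subsequence, is *slow* if
$$\lim_{\delta\to0}\ \limsup_{n\to\infty}\ \bar\tau(\delta n)\,D(f_n)=0 .$$
We shall use the fact that a $j$-gon has approximately $c\,4^jj^{-3/2}$ triangulations.

**Lemma 7.1.** *A uniformly bounded slow sequence has a subsequence which converges to a function of $\Lambda$.*

*Proof.* Mark the sides $\lfloor jn/K\rfloor$, and let $\mathcal D^0$ and $\mathcal D^1$ be the two colour classes of branch triangles. Set $h_n=\mathbb E[f_n\mid\mathcal D^0]$ and $u_n=\mathbb E[h_n\mid\mathcal D^1]$. By (2.1), $\limsup_n\|f_n-u_n\|_2$ tends to $0$ as $K\to\infty$. So it is enough to treat $(u_n)$ for fixed $K$.

For each shape of the tree of branch triangles, we view $h_n$ as a step function of the positions of the vertices. Along a subsequence, it converges weakly-$*$ in $L^\infty$.

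Given $\mathcal D^1$, the triangles of $\mathcal D^0$ are independent. The probability of each is proportional to the product of the numbers of triangulations of its three adjacent polygons. In the coupling, $\mathcal D^1$ converges a.s. to triangles whose vertices are distinct and differ from the marks. The rescaled conditional density then converges in $L^1$, by dominated convergence: its only singularities have the form $(y+y')^{-3/2}$ in two of the coordinates. Therefore $u_n$ converges a.s. to a function of $\Lambda$. ∎

Let $\Delta$ be the branch triangle of the sides $0$, $\lfloor n/3\rfloor$ and $\lfloor2n/3\rfloor$. Decomposing at such a central triangle is an idea of [23], also used in [11, 13].

**Lemma 7.2.** *If $(f_n)$ is slow and $\|f_n\|_2\le1$, then the variables $|\mathbb E[f_n\mid\Delta]|^2$ are uniformly integrable.*

*Proof.* Fix $\varepsilon>0$, and choose $\delta$ with $\limsup\bar\tau(4\delta n)D(f_n)<\varepsilon$. Mark $K$ independent uniform sides. Let $\mathcal D$ be a colour class of their branch triangles which does not contain $\Delta$. For a set $d$ of triangles, let $h(d)=\mathbb E[f_n\mid d\subset T_n]$.

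Let $n_1,n_2,n_3$ be the numbers of sides of the three polygons beyond $\Delta$. Let $n_1',n_2',n_3'$ be those of the three polygons adjacent to $\Delta$ in the dissection $\mathcal D\cup\{\Delta\}$. Let $E$ be the event that the marks are distinct, that their gaps are at most $\delta n$, and that $n_i'\ge\alpha n_i$ for each $i$.

Given $\Delta$, the three trees beyond it are uniform. The number $n_i'$ is at least the size of the part of the $i$th tree attached to the root edge of the sub-tree spanned by its marks. As $n_i\to\infty$, the proportion of the tree in this part converges in law to a positive variable, by Section 2.2. For bounded $n_i$, the inequality $n_i'\ge\alpha n_i$ is automatic when $\alpha$ is small. So we can choose $K$, and then $\alpha$, such that $\mathbb P(E^c\mid\Delta)\le\varepsilon$ for every value of $\Delta$ and all large $n$.

Using (2.1) for both colours, we deduce that
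$$\big\|\mathbb E[f_n\mid\Delta]-\mathbb E[h(\mathcal D)\mathbf 1_E\mid\Delta]\big\|_2\lesssim\sqrt\varepsilon .$$
For a pair $(d,\Delta)$ which can occur on $E$, counting triangulations gives
$$\frac{\mathbb P(d\subset T_n\mid\Delta)}{\mathbb P(d\subset T_n)}=\frac{\mathbb P(\Delta\in T_n\mid d\subset T_n)}{\mathbb P(\Delta\in T_n)}\lesssim\prod_{i=1}^3\Big(\frac{n_i}{n_i'}\Big)^{3/2}\le\alpha^{-9/2}.$$
Summing over the marks and the possible colour classes $d$, we get $|\mathbb E[h(\mathcal D)\mathbf 1_E\mid\Delta]|\lesssim\alpha^{-9/2}\,\mathbb E|f_n|$. Thus $\mathbb E[f_n\mid\Delta]$ is within $C\sqrt\varepsilon$ in $L^2$ of a uniformly bounded variable. ∎

**Lemma 7.3.** *If $(f_n)$ is uniformly bounded, $f_n\to f$ and $nD(f_n)\to0$, then $f$ is constant.*

*Proof.* By Theorem 6.2(ii), $f$ is orthogonal to every monomial of nonzero frequency. By Proposition 4.2, $f$ is invariant under rotations.

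Now fix three marks and one of the three faces $B$ of their branch triangle. In $T_n$, given this triangle and the two other polygons, the polygon $B$ is uniformly triangulated. Let $\chi$ be a bounded continuous function of the triangle and of the two other fillings. Let $F$ be a monomial of nonzero frequency. We apply Theorem 6.2(ii) inside $B$, multiply by $\chi$ and take expectations. This gives
$$\big|\mathbb E[f\,\chi\,F(\text{filling of }B)]\big|^2\lesssim\limsup_n\ nD(f_n)=0 .$$
So $f$ is a.s. unchanged when the filling of $B$ is rotated by a uniform angle. Using rational marks, we get this for every side of every triangle of $\Lambda$.

In terms of trees, this has the following meaning. Graft a branch point carrying two Brownian trees on a uniform leaf of a third Brownian tree. Then a.s. $f$ does not depend on the choice of that leaf.

Let $V$ be a tree with $K-1$ leaves, and let $V^{(j)}$ be obtained by replacing its leaf $j$ by a cherry. We give all the trees $V^{(j)}$ the same decorations on $V$ and the same two on the cherry. We deduce that $\mathbb E[f\mid T_K=V^{(j)}]$ does not depend on $j$.

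These moves connect all trees. Indeed, removing a cherry and growing one on the last leaf increases the depth of the last leaf, and this can be repeated until the tree is a comb. Hence $\mathbb E[f\mid T_K]$ is constant. It tends to $f$ as $K\to\infty$. ∎

**Theorem 7.4.** *There are constants $0<c<C$ such that $cn\le\tau_n\le Cn$ for all $n\ge4$. The relaxation time of the flip walk is thus of order $n^2$.*

*Proof.* For the lower bound, we apply Theorem 6.2(i) to $F=b_1$. This variable has mean zero and, by Proposition 4.1, positive variance.

Assume that $\tau_n/n$ is unbounded. We take a subsequence along which $\tau_n/n\to\infty$ and $\tau_j/j\le\tau_n/n$ for all $j\le n$. Then $\bar\tau(\delta n)\le\delta\tau_n$ for $\delta\le1$. Let $f_n$ be real, with mean $0$, norm $1$ and $D(f_n)=1/\tau_n$. This sequence is slow.

The polygons beyond $\Delta$ have at most $2n/3+3$ sides. So (2.1) gives $\|\mathbb E[f_n\mid\Delta]\|_2^2\ge1/4$ for large $n$. By Lemma 7.2, truncating and centering this conditional expectation gives uniformly bounded functions $u_n$ with
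$$\mathbb E\,u_n=0\quad\text{and}\quad\mathbb E[f_nu_n]\ge1/8 .$$

Let $\hat f_n$ be $f_n$ truncated at a fixed level $M$. Then $\mathbb E|f_n-\hat f_n|\le1/M$, so $\mathbb E[\hat f_nu_n]\ge1/16$ if $M$ is large. Also $D(\hat f_n)\le D(f_n)=o(1/n)$. By Lemmas 7.1 and 7.3, a subsequence of $(\hat f_n)$ converges to a constant. Along it, $\mathbb E[\hat f_nu_n]\to0$, which is a contradiction. ∎

## 8. A tree-valued process

Let $(T_n(s),s\ge0)$ be the stationary chain in which every diagonal is flipped at rate $n$. It makes about $n^2$ flips per unit of time.

**Theorem 8.1.** *Every sequence of integers tending to infinity has a subsequence along which the finite-dimensional distributions of $(T_n(s),s\ge0)$ converge, for the Hausdorff distance, to those of a process $(\Lambda_s,s\ge0)$ with the following properties.*

(i) *It is a stationary reversible Markov process, and $\Lambda_s$ is distributed as $\Lambda$.*

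(ii) *Its semigroup $(P_s)$ is strongly continuous on $L^2(\Lambda)$, so the process is continuous in probability. Moreover, $\mathbb E|b_k(\Lambda_s)-b_k(\Lambda_0)|^2\le C_ks$.*

(iii) *For every $f\in L^2(\Lambda)$, we have $\|P_sf-\mathbb Ef\|_2\le e^{-cs}\|f-\mathbb Ef\|_2$.*

(iv) *Jointly, the dual trees divided by $\sqrt n$ converge, for the Gromov–Hausdorff–Prokhorov distance, to the CRTs coded by the $\Lambda_s$, with a fixed normalization.*

*The constants $c>0$ and $C_k$ do not depend on the subsequence.*

*Proof.* Let $(P^n_s)$ be the semigroup of the chain. Its Dirichlet form is $nD$. Let $F$ be a monomial, and take $g_n\to F$ as in Theorem 6.2(i). The spectral theorem gives, for $s>0$ and $s'\ge0$,
$$nD(P_s^ng_n)\le\frac{\|g_n\|_2^2}s,\qquad\|P_s^ng_n-P_{s'}^ng_n\|_2^2\le|s-s'|\,nD(g_n)\lesssim|s-s'|.\tag{8.1}$$
By Theorem 7.4, the bounded sequence $(P_s^ng_n)$ is slow. Lemma 7.1 and a diagonal extraction give a subsequence along which it converges for every monomial and every rational $s$. By (8.1), it then converges for every $s\ge0$.

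The operators $P_s^n$ are contractions and the polynomials are dense. So there are contractions $P_s$ of $L^2(\Lambda)$ such that
$$f_n\to f\quad\Longrightarrow\quad P_s^nf_n\to P_sf .\tag{8.2}$$
It follows that $(P_s)$ is a symmetric semigroup which preserves positivity and constants. The estimate (8.1) gives its strong continuity, and Theorem 7.4 gives (iii).

Let $f^0_n,\dots,f^l_n$ be uniformly bounded sequences with $f_n^j\to f^j$. Applying (8.2) repeatedly, we get for $s_0<\dots<s_l$
$$\mathbb E\prod_{j=0}^lf_n^j(T_n(s_j))\ \longrightarrow\ \mathbb E\Big[f^0\,P_{s_1-s_0}\big(f^1\cdots P_{s_l-s_{l-1}}f^l\big)\Big].\tag{8.3}$$
The right side defines the finite-dimensional distributions of the stationary Markov process with semigroup $(P_s)$. Since $T_n\to\Lambda$ a.s., we may take for the $f_n^j$ any continuous functions of the triangulation. This proves the convergence and (i). The bound in (ii) follows from (8.3) and
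$$\mathbb E|g_n(T_n(s))-g_n(T_n(0))|^2\le2sn\,D(g_n).$$

Finally, in the coupling of Section 2.2 the dual trees grow by Rémy's algorithm. So, divided by $\sqrt n$, they converge a.s. in the Gromov–Hausdorff–Prokhorov sense to a fixed multiple of the CRT [5, 12]. The limit is a symmetric function of the marks. By the Hewitt–Savage law, it is a function of $\Lambda$. We may therefore include bounded continuous functions of the rescaled tree in (8.3), which proves (iv). ∎

**Remark 8.2.** Properties (ii) and (iii) show that the limit is neither constant in time nor independent at distinct times. By Theorems 6.2 and 7.4, the walk has the first behaviour on every time scale $o(n^2)$, and the second on every time scale much larger than $n^2$.
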